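\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[scale=0.75, centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

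\title[Soliton resolution in localized $\chi^3$ media]{Soliton resolution without symmetry for cubic NLS equations and systems in localized $\chi^3$ media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the cubic Schr\"odinger system of third-harmonic generation on $\R^3$, with a spatially localized nonlinear susceptibility and arbitrary smooth, compactly supported potentials. For a generic smooth susceptibility, we prove that every solution bounded in $H^1$ is the sum of a free wave, a modulated standing wave, and a remainder that tends to zero in $\dot H^1$. No symmetry, smallness, mass-resonance or spectral condition is assumed. The result covers the scalar cubic NLS, for which we also prove resolution, in $\dot H^s$ with $0<s<1$, for every bounded coefficient whose support is compact and has dense, connected complement. The proofs use no virial or Morawetz estimate. They rest on the fact that, outside the medium, a solution which does not radiate has a one-sided time spectrum.
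\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long time behavior of large solutions to
\begin{equation}\label{SNLS}
\left\{
\begin{aligned}
i\partial_t u+\Delta u-u+W_1u&=-\left(a_1|u|^2+a_3|v|^2\right)u-3a_4\overline u^2v,\\
i\gamma\partial_t v+\Delta v-\mu v+W_2v&=-\left(a_2|v|^2+a_3|u|^2\right)v-a_4u^3,
\end{aligned}
\right.
\end{equation}
where $U=(u,v):\R\times\R^3\to\mathbb C^2$. The parameters $\gamma>0$, $\mu\in\R$ and the real potentials $W_1,W_2\in C_c^\infty(\R^3)$ are arbitrary and fixed throughout. The system describes a wave and its third harmonic in a Kerr medium, and the coefficient $a=(a_1,\dots,a_4):\R^3\to\R^4$ represents the $\chi^3$ susceptibility. Taking $u=0$ gives the scalar cubic NLS.

For the homogeneous medium, $W_j=0$ and $a\equiv(\frac19,9,2,\frac19)$, Ardila, Dinh, and Forcella \cite{ADF} separated scattering from blow-up below the ground state, under assumptions on the symmetry of the data or on $\gamma$. Assumptions of this kind were recently removed for related equations; see \cite{IN} for scattering and \cite{Yang} for blow-up. These results depend on the sign of a virial functional, which is lost above the ground state. For data of any size, the soliton resolution conjecture predicts that a bounded solution splits into radiation and solitary waves. We prove such a statement when the medium is localized in space, so that solitary waves are standing waves.

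For $c\in\R^4$ put
\[
N_c(U)=\frac{c_1}4|u|^4+\frac{c_2}4|v|^4+\frac{c_3}2|u|^2|v|^2+c_4\RE(\overline u^3v),\qquad F_c=2\,\frac{\partial N_c}{\partial\overline U}.
\]
The right-hand side of \eqref{SNLS} is $-F_{a(x)}(U)$. The system is locally well-posed in $H^1$ (see \cite{Caz}). It conserves the mass $\|u\|_{L^2}^2+3\gamma\|v\|_{L^2}^2$ and the energy
\[
\frac12\int\left(|\nabla U|^2+(1-W_1)|u|^2+(\mu-W_2)|v|^2\right)dx-\int N_{a(x)}(U)\,dx.
\]
A \emph{bounded solution} is a distributional solution in $L^\infty([0,\infty);H^1)$. If the medium is defocusing, that is, $N_{a(x)}\le0$ for all $x$, then every $H^1$ datum gives a bounded solution. We write $S(t)=(e^{it(\Delta-1)},e^{it(\Delta-\mu)/\gamma})$ for the free propagator.

\begin{definition}
We denote by $\Qc(a)$ the set of $Q=(\phi,\psi)\in H^1$, including $Q=0$, such that $(e^{i\omega t}\phi,e^{3i\omega t}\psi)$ solves \eqref{SNLS} for some $\omega\in\R$ with
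\begin{equation}\label{adm}
\omega+1\ge0\ \text{ unless }\phi=0,\qquad 3\gamma\omega+\mu\ge0\ \text{ unless }\psi=0.
\end{equation}
\end{definition}

Condition \eqref{adm} excludes frequencies in the interior of the continuous spectrum. For compactly supported $a$, let $\Omega(a)$ be the unbounded component of the complement of $\supp a\cup\supp W_1\cup\supp W_2$.

To define the class of media, fix
\begin{itemize}
\item a background $a^0\in C_c^\infty(\R^3;\R^4)$;
\item a closed convex cone $\Cc\subset\R^4$ with non-empty interior, for instance $\R^4$ or $\{c:N_c\le0\}$;
\item a set $O$ which is either $\R^3$ or an open ball with $\partial O\subset\Omega(a^0)$.
\end{itemize}
Let $X$ be the set of coefficients $a^0+b$, where $b$ is a $\Cc$-valued Schwartz function vanishing outside $O$. With the Schwartz topology, $X$ is a complete metric space.

\begin{theorem}\label{Th1}
There is a dense $G_\delta$ set $\Gc\subset X$ with the following property. If $a\in\Gc$ and $U$ is any bounded solution to \eqref{SNLS}, then there are $U_+\in H^1$ and profiles $Q(t)\in\Qc(a)$, bounded in $H^1$, such that
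\begin{equation}\label{resol}
\lim_{t\to\infty}\|U(t)-S(t)U_+-Q(t)\|_{\dot H^1}=0.
\end{equation}
\end{theorem}

By interpolation, \eqref{resol} also holds in $L^q$ for $2<q\le6$. It is the equation that is generic: no bounded solution is excluded. The choice $a^0=0$, $O=\R^3$ gives generic Schwartz coefficients. One may instead take $a^0=(\frac19,9,2,\frac19)$ on an arbitrarily large ball, and confine the generic part to an arbitrarily small ball $O$ outside $\supp a^0$. Some coefficients must be discarded. For example, if $a_3=a_4=0$, the two components can be solitons with unrelated frequencies.

The theorem gives a sharp scattering condition that needs no repulsivity of $a$.

\begin{corollary}\label{Cor}
Let $W_1=W_2=0$ and $a\in\Gc$, and put $K_*=\inf\{\|\nabla Q\|_{L^2}^2:Q\in\Qc(a)\setminus\{0\}\}$. Then $K_*\in(0,\infty]$, and every bounded solution with $\liminf_{t\to\infty}\|\nabla U(t)\|^2_{L^2}<K_*$ scatters in $H^1$. If $a$ is also defocusing, every $H^1$ solution scatters.
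\end{corollary}

Our second result is for the scalar equation
\begin{equation}\label{NLS}
i\partial_tv+\Delta v+a(x)|v|^2v=0,\qquad x\in\R^3.
\end{equation}
It replaces genericity by an explicit condition, which says that the medium is porous.

\begin{theorem}\label{Th2}
Let $a\in L^\infty(\R^3;\R)$. Assume that the essential support $K$ of $a$ is compact, and that $\R^3\setminus K$ is dense and connected. For every bounded solution $v$ to \eqref{NLS} there are $v_+\in H^1$, $\omega(t)\ge0$, and an $H^1$-bounded family $Q(t)$ with $-\Delta Q+\omega Q=a|Q|^2Q$, such that
\[
\lim_{t\to\infty}\|v(t)-e^{it\Delta}v_+-Q(t)\|_{\dot H^s}=0\qquad\text{for all }0<s<1.
\]
\end{theorem}

An example is the indicator function of $C\times C\times C$, where $C$ is a Cantor set of positive measure. This equation is focusing and has standing waves of every frequency $\omega>0$. Any bounded, compactly supported coefficient satisfies the hypothesis after it is set to zero on a suitable set of arbitrarily small measure.

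\begin{remark}
Theorem \ref{Th1} also yields resolution for the scalar equation with a fixed potential and a generic coefficient, either unrestricted or defocusing. Take $u=0$ and $\Cc=\R^4$ or $\Cc=\{c_2\le0\}$. By the Kuratowski--Ulam theorem, a generic $a_2$ is the second component of some $a\in\Gc$.
\end{remark}

\begin{remark}
We do not treat the translation-invariant equation. Outside the defocusing case, boundedness is a hypothesis. We prove attraction to the set $\Qc(a)$, and we do not claim that $Q(t)$ converges up to phase, or that the remainder tends to zero in $L^2$.
\end{remark}

We now compare these statements with earlier work. Tao split bounded solutions into radiation and a weakly bound part for the radial cubic NLS on $\R^3$ \cite{T1}, and obtained compact attractors in high dimensions \cite{T2,T3}. Related decompositions for general localized interactions are due to Soffer and Wu \cite{SoWu}. These works leave open whether the bound part consists of standing waves. For small data in a trapping potential this is known under Fermi golden rule hypotheses \cite{SW,CM}, and Sigal \cite{Sig} showed that periodic and quasi-periodic solutions of the linear equation are generically destroyed by nonlinear perturbations. For large data, the known resolution theorems use special structure, such as integrability \cite{BJM}, self-duality \cite{KKO}, or channels of energy for radial waves \cite{DKM}.

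Komech \cite{Kom} conjectured global attraction to standing waves for \emph{generic} $U(1)$-invariant Hamiltonian equations. Such attraction was proved in \cite{KK} for the Klein--Gordon equation with a point nonlinearity, by means of Titchmarsh's convolution theorem. That argument needs a bounded spectral gap, whereas the Schr\"odinger gap is a half-line. Theorem \ref{Th1} proves the conjectured attraction for the class \eqref{SNLS}. We know of no earlier result of this kind for large, non-symmetric solutions of a Schr\"odinger equation on $\R^3$.

The new step is a rigidity theorem for solutions that neither emit nor receive radiation. We describe it for \eqref{NLS}. At a point $x$ outside the medium, such a solution satisfies $v(\cdot,x)\in H^\infty$, the Hardy space of the upper half-plane. Suppose that $G(v(\cdot,x))\in H^\infty$ near a very small grain of nonlinear material. The field of the grain is proportional to $|v|^2v/|x-x_0|$, and it cannot be cancelled by the smooth field of the rest of the medium. Hence the derivative of $G$ in the direction $|v|^2v$ also belongs to $H^\infty$, up to a small error. Iterating with smaller and smaller grains gives, in the limit, $|v|^{2k}v\in H^\infty$ for all $k$. This forces $|v|$ to be constant in time. A later term in the field of the grain shows that the phase is linear in time, and unique continuation finishes the argument.

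Several ingredients are borrowed. The extraction of $U_+$ and the double Duhamel formula follow \cite{T1,T2,CKSTT}. The idea of restricting the time spectrum of limit trajectories comes from \cite{KK}. For the linear Helmholtz equation, it is known that small or irregular sources tend to radiate \cite{BL}, and that this is related to free boundary problems \cite{CV,SS}.

\subsection{Notations}
We write $U=(u_1,u_2)=(u,v)$, $(\gamma_1,\mu_1)=(1,1)$, $(\gamma_2,\mu_2)=(\gamma,\mu)$, and $\Gamma=\operatorname{diag}(\gamma_1,\gamma_2)$. With $H_j=\mu_j-i\gamma_j\partial_t$, the system reads
\[
(H_j-\Delta)u_j=f_j,\qquad f=f[U]:=F_{a(x)}(U)+(W_1u_1,W_2u_2).
\]
Operators written without the index $j$ act componentwise. A \emph{polynomial} in complex variables may also depend on their conjugates. We fix a metric on $\Yc=C(\R;L^2_{\rm loc})$ that induces locally uniform convergence. The set $\Sigma\subset\Yc$ consists of all functions $(e^{i\omega t}\phi,e^{3i\omega t}\psi)$ satisfying \eqref{adm}. It is closed, because the frequencies of a convergent sequence with non-zero limit converge. Constants may depend on $\gamma,\mu,W_1,W_2$.

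\subsection{Structure of the paper}
Section \ref{sec:pre} reduces the problem to non-radiative solutions. Section \ref{sec:ext} studies these solutions outside the medium and near a small grain. Section \ref{sec:rig} contains the rigidity argument, and Section \ref{sec:main} proves the main results. The lemmas of Section \ref{sec:pre} are proved in Appendix \ref{app}.

\section{Preliminary tools}\label{sec:pre}

In this section all coefficients are measurable, with $\langle x\rangle^3a\in L^\infty$.

\subsection{Non-radiative solutions}

\begin{definition}
A solution $U\in L^\infty(\R;H^1)$ to \eqref{SNLS} is \emph{non-radiative} if $S(-t)U(t)\rightharpoonup0$ as $t\to+\infty$ and as $t\to-\infty$. We denote by $\Nc_n(a)$ the set of such solutions with $\sup_t\|U(t)\|_{H^1}\le n$.
\end{definition}

\begin{lemma}\label{lem-comp}
If $a_k\to a$ uniformly and $U_k\in\Nc_n(a_k)$, then a subsequence of $U_k$ converges in $\Yc$ to an element of $\Nc_n(a)$.
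\end{lemma}

\begin{lemma}\label{lem-asym}
Let $U$ be a solution with $\sup_{t\ge0}\|U(t)\|_{H^1}\le n$. Then $S(-t)U(t)$ has a weak limit $U_+$ in $H^1$. Every sequence $t_k\to\infty$ has a subsequence along which $U(t_k+\cdot)\to V$ in $\Yc$ for some $V\in\Nc_n(a)$, and
\[
U(t_k)-S(t_k)U_+\to V(0)\quad\text{in }\dot H^s,\quad 0<s<1.
\]
If $a$ is Lipschitz, this convergence also holds for $s=1$.
\end{lemma}

\begin{lemma}\label{lem-reg}
Let $a,W_1,W_2$ be supported in the ball $B_R$, and let $\|a\|_{L^\infty}\le A$. For $U\in\Nc_n(a)$ and $k\ge0$,
\[
\sup_{t\in\R}\|\partial_t^kU(t)\|_{H^2(B_R)}\le C(k,n,A,R).
\]
In particular, $\partial_t^kU$ is bounded and $\frac12$-H\"older continuous on $\R\times B_R$, with constants of the same type.
\end{lemma}

\subsection{Unique continuation}

\begin{lemma}\label{lem-uc}
\begin{itemize}
\item[(i)] Let $\Omega\subset\R^3$ be open and connected, and let $(H_j-\Delta)w=0$ in $\R\times\Omega$. If $w=0$ on $\R\times D$ for some ball $D\subset\Omega$, then $w=0$.
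\item[(ii)] Let $w=(w_1,w_2)$ be supported in $\R\times B_R$, with $w\in L^\infty_tH^2_x$ and $\partial_tw\in L^\infty_tL^2_x$. If $|(H-\Delta)w|\le C|w|$, then $w=0$.
\end{itemize}
\end{lemma}

\section{Exterior estimates}\label{sec:ext}

In this section $a$ is bounded and compactly supported, and $U$ is non-radiative. By Lemma \ref{lem-reg}, $f$ and all its time derivatives are bounded.

\subsection{The time spectrum}
Let $\widehat g(\omega)=\int e^{-i\omega t}g(t)\,dt$ and $I_j=\{\omega:\gamma_j\omega+\mu_j<0\}$. Put
\[
\kappa_j=\sqrt{\gamma_j\omega+\mu_j}\ \text{ off }I_j,\qquad \kappa_j=-i\sqrt{|\gamma_j\omega+\mu_j|}\ \text{ on }I_j,
\]
and let $T_j(\rho)$, $\rho\ge0$, be the Fourier multiplier $e^{-\rho\kappa_j(\omega)}$ in time.

For every $m$ there is $L$ such that $\rho\mapsto(1+\omega^2)^{-L}e^{-\rho\kappa_j}$ is a $C^m$ map from $[0,\infty)$ to $W^{1,3/2}(\R)$. By the Hausdorff--Young inequality, functions in this space have integrable inverse Fourier transform. Hence $T(\rho)$ acts on the space $C_b^\infty(\R)$ of functions with all derivatives bounded, and it depends smoothly on $\rho\ge0$. Since $T''=HT$,
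\begin{equation}\label{Taylor}
T(\rho)g=g+\rho\,T'(0)g+\tfrac12\rho^2Hg+O(\rho^3)
\end{equation}
as $\rho\to0$, uniformly in $t$ and on bounded subsets of $C_b^\infty(\R)$.

\begin{lemma}\label{lem-rep}
We have
\begin{equation}\label{rep}
U(\cdot,x)=\int\frac{T(|x-y|)f(\cdot,y)}{4\pi|x-y|}\,dy.
\end{equation}
The same formula holds with $\overline\kappa_j$ in place of $\kappa_j$.
\end{lemma}

\begin{proof}
Since $S(-t)U(t)\rightharpoonup0$ as $t\to-\infty$, Duhamel's formula gives
\begin{equation}\label{Duh}
U(t)=i\Gamma^{-1}\int_0^\infty S(\sigma)f(t-\sigma)\,d\sigma.
\end{equation}
The integral converges absolutely in $L^3_{\rm loc}$, because $\|S(\sigma)\|_{L^{3/2}\to L^3}\lesssim\sigma^{-1/2}$ and $\|S(\sigma)\|_{L^1\to L^\infty}\lesssim\sigma^{-3/2}$.

Insert a factor $e^{-\delta\sigma}$ in \eqref{Duh}. The resulting operator is the multiplier $(\gamma_j(\omega-i\delta)+\mu_j-\Delta)^{-1}$ in time. It is therefore given by the right-hand side of \eqref{rep}, with $\kappa_j$ replaced by the principal root $\sqrt{\gamma_j(\omega-i\delta)+\mu_j}$. As $\delta\downarrow0$, the weighted symbols converge in $W^{1,3/2}$ by dominated convergence. This proves \eqref{rep}. The condition at $t=+\infty$ gives the second formula in the same way.
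\end{proof}

For $j=1,2$, let $\Hc_j$ be the space of bounded continuous $g:\R\to\mathbb C$ with $\widehat g=0$ on $I_j$. Let $\Hc_0$ be the space of constants. By separability of $L^1$, there are countable sets $\Tc_j\subset L^1(\R)$, $j=0,1,2$, such that a bounded continuous $g$ belongs to $\Hc_j$ if and only if $\int g\theta\,dt=0$ for all $\theta\in\Tc_j$.

The next statement is a form of Rellich's lemma.

\begin{lemma}\label{lem-Rel}
For $x\in\Omega(a)$ and $j=1,2$, we have $u_j(\cdot,x)\in\Hc_j$.
\end{lemma}

\begin{proof}
Let $f$ be supported in $B_R$, and write $k=|\kappa_j(\omega)|$ on $I_j$. There, the two kernels in Lemma \ref{lem-rep} are $e^{\pm ik|x-y|}/(4\pi|x-y|)$. Fix a spherical harmonic of degree $l$, and let $g(t,\rho)$ be the corresponding coefficient of $u_j$ on the sphere $|x|=\rho>R$. The addition formula for these kernels gives
\[
\widehat g(\omega,\rho)=A^+(\omega)h_l^+(k\rho)=A^-(\omega)h_l^-(k\rho)\quad\text{in }\mathcal D'(I_j),
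\]
where $h_l^\pm$ are the spherical Hankel functions and the distributions $A^\pm$ do not depend on $\rho$. Differentiate in $\rho$. The Wronskian of $h_l^+(k\rho)$ and $h_l^-(k\rho)$ is smooth and non-zero on $I_j$, so $A^\pm=0$. This proves the claim for $|x|>R$.

For $\theta\in\Tc_j$, the function $\int u_j(t+s,x)\theta(s)\,ds$ solves the free equation in $\R\times\Omega(a)$ and vanishes for $|x|>R$. Lemma \ref{lem-uc}(i) completes the proof.
\end{proof}

\begin{lemma}\label{lem-Hardy}
Let $j\in\{1,2\}$. If $|g|^{2k}g\in\Hc_j$ for all $k\ge0$, then $|g|$ is constant.
\end{lemma}

\begin{proof}
By the Weierstrass theorem, $h(|g|^2)g\in\Hc_j$ for every continuous $h$. If $|g|$ is not constant, we can choose $h$ so that this function vanishes on an interval but not identically. After multiplication by $e^{i\mu_jt/\gamma_j}$, it is the boundary value of a bounded holomorphic function in the upper half-plane. Such a function cannot vanish on a boundary interval unless it is zero.
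\end{proof}

\subsection{The field of a small grain}
For $c\in\R^4$ and a polynomial $G(U)$, define
\[
D_cG(U)=\frac d{ds}\Big|_{s=0}G\big(U+sF_c(U)\big),\qquad s\in\R.
\]
Writing $F_{c,j}$ for the components of $F_c$, we also set
\[
Y_{j,c}=\RE\left(\overline{H_ju_j}\,F_{c,j}(U)+3\,\overline u_j\,H_j[F_{c,j}(U)]\right).
\]
This is a polynomial in $(U,\partial_tU)$. Both $D_cG$ and $Y_{j,c}$ are linear in $c$.

Fix $\beta\in C_c^\infty(B_1)$ with $\beta\ge0$ and $\int\beta=4\pi$.

\begin{proposition}\label{prop-grain}
Let $a\in C_c^\infty(\R^3;\R^4)$, $x_0\in\Omega(a)$, $c\in\R^4$, and let $n,\nu\ge1$ be integers. For small $d>0$ put
\[
r=d^6,\qquad\eps=r^{\nu+4},\qquad a_d=a+r^{\nu+1}\beta\Big(\frac{x-x_0}r\Big)c,
\]
so that $\|a_d-a\|_{C^\nu}\lesssim r$. There are a finite set $E\subset\Z^3\setminus\{0\}$ and real numbers $\lambda_y,\lambda'_y$, depending only on $\nu$, such that for every polynomial $G(U)$ and $j=1,2$,
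\begin{align}
D_cG(U(t,x_0))&=\frac d\eps\sum_{y\in E}\lambda_y\,G(U(t,x_0+dy))+O(d),\label{grain1}\\
Y_{j,c}(t,x_0)&=\frac1{\eps d}\sum_{y\in E}\lambda'_y\,|u_j(t,x_0+dy)|^2+O(d).\label{grain2}
\end{align}
The errors are uniform in $t\in\R$ and $U\in\Nc_n(a_d)$.
\end{proposition}

\begin{proof}
The bounds of Lemma \ref{lem-reg} are uniform in $d$. In \eqref{rep}, write $U=P^0+w$, where $w$ is the contribution of the grain $|y-x_0|\le r$. The sources of $P^0$ stay at a fixed distance from $x_0$. Thus, on a fixed ball around $x_0$, all derivatives of $P^0$ in $(t,x)$ are uniformly bounded and $\Delta P^0=HP^0$.

Let $F(t)=F_c(U(t,x_0))$. In the grain, $F_c(U(\cdot,y))=F+O(r^{1/2})$ in $C_b^\infty(\R)$. For $\rho=|x-x_0|\sim d$ we obtain
\[
w(\cdot,x)=\eps\left(\frac{T(\rho)F}\rho+O\Big(\frac{r^{1/2}}d+\frac r{d^2}\Big)\right).
\]
Put $P=P^0+\eps T'(0)F$. By \eqref{Taylor},
\begin{equation}\label{exp}
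U=P+\eps\Big(\frac F\rho+\frac\rho2HF\Big)+O(\eps d^2),\qquad\rho\sim d.
\end{equation}
Moreover $w(\cdot,x_0)=O(\eps/r)$ in $C_b^\infty(\R)$. Therefore
\begin{equation}\label{centre}
P=U+O(d),\qquad\Delta P=HU+O(d)\qquad\text{at }x_0.
\end{equation}

Let $M=6(\nu+4)+2$, so that $d^M=\eps d^2$. The functions
\begin{equation}\label{list}
1,\ m,\ \dots,\ m^{M-1},\quad |m|^{-1},\quad\sgn m,\quad|m|
\end{equation}
are linearly independent on $\Z\setminus\{0\}$, as one sees by considering $m>0$ and $m<0$ separately. They are therefore independent on a finite subset $E_0$. The coefficient of each of them in a linear combination is then a fixed linear function of the values on $E_0$.

Let $x=x_0+dme_i$, where $m\in E_0$ and $e_i$ is a coordinate vector. Below, $p(m)$ denotes a polynomial of degree less than $M$, with coefficients depending on $t$ and $d$. Taylor's formula for $G(P)$, together with \eqref{exp} and \eqref{centre}, gives
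\[
G(U(t,x))=p(m)+\frac\eps{d|m|}D_cG(U(t,x_0))+O(\eps).
\]
Extracting the coefficient of $|m|^{-1}$ proves \eqref{grain1}.

For $G=|u_j|^2$ we keep two more terms. Since $\eps^2d^{-2}\le\eps d^2$,
\begin{align*}
|u_j(t,x)|^2=p(m)&+\frac{2\eps}{d|m|}\RE(\overline P_jF_j)+2\eps\sgn(m)\RE(\partial_i\overline P_j\,F_j)\\
&+\eps d|m|\RE\left(\partial_i^2\overline P_j\,F_j+\overline P_jH_jF_j\right)+O(\eps d^2),
\end{align*}
where $P_j$ and its derivatives are evaluated at $x_0$. Extract the coefficient of $|m|$, sum over $i=1,2,3$, and use \eqref{centre}. This proves \eqref{grain2}.
\end{proof}

\section{Rigidity criteria}\label{sec:rig}

\subsection{A criterion for standing waves}
The following result allows us to recognize a standing wave from its values on a small ball outside the medium.

\begin{proposition}\label{prop-crit}
Let $a$ be bounded and compactly supported, and let $U$ be non-radiative. Suppose that, for every $x$ in a ball $D\subset\Omega(a)$, we have $u^3(\cdot,x)\in\Hc_2$ and the quantities
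\[
|u_j|^2,\qquad|u_j|^2\IM(\overline u_j\partial_tu_j)\quad(j=1,2),\qquad\RE(\overline u^3v)
\]
do not depend on $t$. Then $U\in\Sigma$.
\end{proposition}

\begin{proof}
On $D$ we have $u_j(t,x)=e^{i\omega_j(x)t}u_j(0,x)$. Suppose that $u_j(0,x_1)\neq0$ for some $x_1\in D$. By Lemma \ref{lem-reg}, $\sup_t|u_j(t,x)-u_j(t,x_1)|<|u_j(0,x_1)|$ for $x$ near $x_1$. This forces $\omega_j(x)=\omega_j(x_1)$. Hence in all cases $(\partial_t-i\omega_j)u_j$ vanishes on some ball, for a constant $\omega_j$. Lemma \ref{lem-uc}(i) gives
\[
U=(e^{i\omega_1t}\phi,e^{i\omega_2t}\psi)\quad\text{in }\R\times\Omega(a).
\]
Here $\phi$ and $\psi$ solve Helmholtz equations, so they are real-analytic in $\Omega(a)$.

If neither vanishes identically, then $\overline\phi^3\psi\ne0$ somewhere in $D$. Since $\RE(\overline u^3v)$ is constant in time, $\omega_2=3\omega_1$. If one of them vanishes identically, its frequency is at our disposal. So we may always write $(\omega_1,\omega_2)=(\omega,3\omega)$.

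For $h\in\R$, both $U(\cdot+h)$ and $(e^{i\omega h}u,e^{3i\omega h}v)$ solve \eqref{SNLS}, and they agree on $\R\times\Omega(a)$. By Lemma \ref{lem-reg}, their difference satisfies the hypotheses of Lemma \ref{lem-uc}(ii). So they agree everywhere, and $U$ is a standing wave.

It remains to check \eqref{adm}. Since $|f_1|\lesssim|u|$, Lemma \ref{lem-uc}(ii) applies to $(u,0)$ when $u$ vanishes in $\Omega(a)$. Thus $u\ne0$ implies $u\not\equiv0$ in $\Omega(a)$. In that case Lemma \ref{lem-Rel} gives $\omega+1\ge0$, and $u^3\in\Hc_2$ gives $3\gamma\omega+\mu\ge0$. If $u=0$ and $v\ne0$, then $v\not\equiv0$ in $\Omega(a)$ for the same reason, and Lemma \ref{lem-Rel} gives $3\gamma\omega+\mu\ge0$.
\end{proof}

\subsection{Enforcing the criterion by perturbation}
Fix integers $n,\nu\ge1$ and an open ball $B$ with $\partial B\subset\Omega(a^0)$. Let
\[
\Ac=a^0+C_c^\infty(B;\Cc),
\]
with the $C^\nu$ distance. For $a\in\Ac$ we still have $\partial B\subset\Omega(a)$, so $\Omega(a)\cap B\ne\emptyset$. For a finite set $Z\subset B$, put $\Ac_Z=\{a\in\Ac:Z\subset\Omega(a)\}$.

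For a polynomial $G(U,\partial_tU)$, a function $\theta\in L^1(\R)$ and a point $x\in B$, define
\[
\Lambda_{G,\theta,x}(U)=\int G(U,\partial_tU)(t,x)\,\theta(t)\,dt.
\]
Let $b_k\to b$ in $\Ac$ and $U_k\in\Nc_n(b_k)$. By Lemmas \ref{lem-comp} and \ref{lem-reg}, a subsequence of $U_k$ converges to some $U\in\Nc_n(b)$, and all the functionals $\Lambda$ converge along it. We call any such $U$ a \emph{limit solution} of $(b_k)$. In particular, if $\Psi$ is a continuous real function of finitely many $\Lambda$'s and $\eta\in\R$, then
\begin{equation}\label{open}
\{b\in\Ac:\Psi(U)<\eta\text{ for all }U\in\Nc_n(b)\}\quad\text{is open in }\Ac.
\end{equation}

\begin{definition}
For $j=0,1,2$, let $\Pc_j$ be the set of polynomials $G(U,\partial_tU)$ with the following property. For every finite $Z\subset B$, $x\in Z$, $\theta\in\Tc_j$ and $\eta>0$, the set
\begin{equation}\label{dense}
\{b\in\Ac_Z:|\Lambda_{G,\theta,x}(U)|<\eta\text{ for all }U\in\Nc_n(b)\}
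\end{equation}
is dense in $\Ac_Z$.
\end{definition}

Informally, $G\in\Pc_j$ if a small change of the medium makes $G(\cdot,x)$ almost belong to $\Hc_j$ for all solutions in $\Nc_n$. The sets \eqref{dense} are open in $\Ac_Z$, so finitely many dense ones have dense intersection. Hence each $\Pc_j$ is a vector space. We also have the following consequence.

\begin{lemma}\label{lem-diag}
Let $a\in\Ac_Z$. Let countably many polynomials $G_i\in\Pc_{j_i}$ and points $x_l\in\Omega(a)\cap B$ be given. Then there are $b_k\in\Ac_Z$ with $b_k\to a$ such that every limit solution satisfies $G_i(U,\partial_tU)(\cdot,x_l)\in\Hc_{j_i}$ for all $i,l$.
\end{lemma}

\begin{proof}
Enumerate the functionals $\Lambda_{G_i,\theta,x_l}$ with $\theta\in\Tc_{j_i}$. Let $Z_k$ be the union of $Z$ and the points occurring in the first $k$ of them. Choose $b_k\in\Ac_{Z_k}$ within distance $1/k$ of $a$ so that these $k$ functionals have modulus less than $1/k$ on $\Nc_n(b_k)$.
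\end{proof}

\begin{lemma}\label{lem-step}
Let $c\in\R^4$. If a polynomial $G(U)$ belongs to $\Pc_j$, then $D_cG\in\Pc_j$. If $|u_i|^2\in\Pc_0$, then $Y_{i,c}\in\Pc_0$.
\end{lemma}

\begin{proof}
Since $\Cc$ spans $\R^4$, we may assume that $c\in\Cc$. Let $(G,G')$ stand for either $(G,D_cG)$ or $(|u_i|^2,Y_{i,c})$, with $j=0$ in the second case. Fix $a\in\Ac_Z$, $x\in Z$, $\theta\in\Tc_j$ and $\eta>0$.

By Lemma \ref{lem-reg}, we can choose $x_0\in(\Omega(a)\cap B)\setminus Z$ so close to $x$ that
\[
|\Lambda_{G',\theta,x}(U)-\Lambda_{G',\theta,x_0}(U)|<\eta/4
\]
whenever $U\in\Nc_n(b)$, $b\in\Ac$ and $\|b-a\|_{L^\infty}\le1$. Let $a_d$ be as in Proposition \ref{prop-grain}, and put $Z'=Z\cup(x_0+dE)$. Removing a small closed ball does not disconnect $\Omega(a)$, and $r<d$. Hence $a_d\in\Ac_{Z'}$ for small $d$.

By \eqref{grain1} or \eqref{grain2}, we can fix $d$ so small that $\|a_d-a\|_{C^\nu}<\eta/2$ and, for some constant $C_d$,
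\begin{equation}\label{ineq}
|\Lambda_{G',\theta,x}(U)|-C_d\sum_{y\in E}|\Lambda_{G,\theta,x_0+dy}(U)|<\frac\eta2
\end{equation}
for all $U\in\Nc_n(a_d)$. By \eqref{open}, the same inequality holds on $\Nc_n(b)$ for all $b$ close to $a_d$.

Since $G\in\Pc_j$, we can choose such a $b\in\Ac_{Z'}\subset\Ac_Z$, with $\|b-a\|_{C^\nu}<\eta$, for which the sum in \eqref{ineq} is less than $\eta/(2C_d)$ on $\Nc_n(b)$. Then $|\Lambda_{G',\theta,x}|<\eta$ on $\Nc_n(b)$. As $\eta$ is arbitrary, $G'\in\Pc_j$.
\end{proof}

\begin{proposition}\label{prop-dense}
For every $a\in\Ac$ there is a sequence $b_k\to a$ in $\Ac$ all of whose limit solutions belong to $\Sigma$.
\end{proposition}

\begin{proof}
Let $e_1,\dots,e_4$ be the standard basis of $\R^4$, and let $j\in\{1,2\}$. By Lemma \ref{lem-Rel}, $u_j\in\Pc_j$. Since
\[
D_{e_j}\big(|u_j|^{2m}u_j\big)=(2m+1)|u_j|^{2m+2}u_j,
\]
Lemma \ref{lem-step} gives $|u_j|^{2m}u_j\in\Pc_j$ for all $m\ge0$.

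We claim that $|u_j|^2\in\Pc_0$. Given $a'\in\Ac_Z$ and $x\in Z$, apply Lemma \ref{lem-diag} to the polynomials $|u_j|^{2m}u_j$ at the point $x$. By Lemma \ref{lem-Hardy}, $|u_j(\cdot,x)|$ is constant for every limit solution of the resulting sequence $b_k'\to a'$. By compactness, for each $\theta\in\Tc_0$ the supremum of $|\Lambda_{|u_j|^2,\theta,x}|$ over $\Nc_n(b_k')$ tends to zero. This proves the claim.

Lemma \ref{lem-step} now gives
\[
Y_{j,e_j}\in\Pc_0,\qquad2\RE(\overline u^3v)=D_{e_4}|v|^2\in\Pc_0,\qquad u^3=D_{e_4}v\in\Pc_2.
\]
Apply Lemma \ref{lem-diag} to these polynomials and to $|u_j|^2$, on a countable dense subset of a ball $D\subset\Omega(a)\cap B$. By continuity, every limit solution satisfies the corresponding conditions on all of $D$. When $|u_j|$ is constant in time,
\[
Y_{j,e_j}=4|u_j|^2\RE(\overline u_jH_ju_j)=4\mu_j|u_j|^4+4\gamma_j|u_j|^2\IM(\overline u_j\partial_tu_j).
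\]
So the hypotheses of Proposition \ref{prop-crit} hold, and $U\in\Sigma$.
\end{proof}

\section{Proofs of the main Theorems}\label{sec:main}

\subsection{Proof of the results for generic media}

\begin{proof}[Proof of Theorem \ref{Th1}]
For $n\ge1$ let
\[
\Gc_n=\{a\in X:\dist_{\Yc}(U,\Sigma)<1/n\text{ for all }U\in\Nc_n(a)\}.
\]
This set is open by Lemma \ref{lem-comp}.

We show that it is dense. Every non-empty open set $\mathcal U\subset X$ contains some $a\in a^0+C_c^\infty(O;\Cc)$: use a cutoff if $O=\R^3$, and a dilation towards the center if $O$ is a ball. In the first case let $B$ be a ball containing the supports of $a,a^0,W_1,W_2$. In the second case let $B=O$. For some $\nu$, the set $\mathcal U$ contains a $C^\nu$ neighborhood of $a$ in $\Ac$. Let $b_k\to a$ be given by Proposition \ref{prop-dense}. By Lemma \ref{lem-comp}, $b_k\in\Gc_n\cap\mathcal U$ for large $k$.

By Baire's theorem, $\Gc=\bigcap_n\Gc_n$ is a dense $G_\delta$ set. Let $a\in\Gc$. A non-radiative solution $V$ belongs to $\Nc_n(a)$ for all large $n$. Since $\Sigma$ is closed, $V\in\Sigma$, and so $V(0)\in\Qc(a)$.

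Finally, let $U$ be a solution with $\sup_{t\ge0}\|U(t)\|_{H^1}\le n$. By Lemma \ref{lem-asym}, the $\dot H^1$ distance from $U(t)-S(t)U_+$ to $\{Q\in\Qc(a):\|Q\|_{H^1}\le n\}$ tends to zero along a subsequence of any sequence $t_k\to\infty$. This proves \eqref{resol}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
Let $Q\in\Qc(a)$. Pairing its equation with $Q$ and using \eqref{adm}, we get
\[
\|\nabla Q\|_{L^2}^2\le4\int N_{a(x)}(Q)\,dx\lesssim\|a\|_{L^3}\|\nabla Q\|_{L^2}^4.
\]
Thus $K_*>0$, and $K_*=\infty$ if $a$ is defocusing.

Take $t_k\to\infty$ with $\lim\|\nabla U(t_k)\|_{L^2}^2<K_*$, and let $V$ be as in Lemma \ref{lem-asym}. Then $V(0)\in\Qc(a)$ and $\|\nabla V(0)\|^2_{L^2}<K_*$, so $V(0)=0$. Hence $U(t_k)-S(t_k)U_+\to0$ in $\dot H^{1/2}$. By the Strichartz estimates, the norm $\eta_k$ of $S(t-t_k)U(t_k)$ in $L^4_tL^6_x([t_k,\infty)\times\R^3)$ tends to zero.

We conclude as in \cite[Lemma 2.1]{ADF}. On every interval $[t_k,T]$,
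\[
\|U\|_{L^4_tL^6_x}\le\eta_k+C\|f\|_{L^2_tW^{1,6/5}_x},\qquad\|f\|_{L^2_tW^{1,6/5}_x}\lesssim\|U\|^2_{L^4_tL^6_x}\|U\|_{L^\infty_tH^1_x}.
\]
For large $k$, a continuity argument gives $f\in L^2([t_k,\infty);W^{1,6/5})$. Therefore $S(-t)U(t)$ converges in $H^1$.
\end{proof}

\subsection{Proof of the result for porous media}
Here the grains are replaced by the following lemma. Its proof is Caffarelli's non-degeneracy argument for the obstacle problem \cite{Caf}.

\begin{lemma}\label{lem-obst}
Let $K\subset\R^3$ be closed with dense complement. Let $h\in W^{2,4}_{\rm loc}(\R^3)$ and $g\in C(\R^3)$ be real-valued, with $h=0$ on $K$ and $\Delta h=g$ off $K$. Then $\Delta h=0$ and $g=0$ almost everywhere on $K$.
\end{lemma}

\begin{proof}
The gradient of a Sobolev function vanishes almost everywhere on its zero set. Hence $\nabla h=0$ and $\nabla^2h=0$ almost everywhere on $K$. Since $\nabla h\in W^{1,4}_{\rm loc}$ is differentiable almost everywhere,
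\begin{equation}\label{flat}
h(x)=o(|x-x_0|^2)\quad\text{as }x\to x_0
\end{equation}
for almost every $x_0\in K$.

Suppose that $g(x_0)\ne0$ at such a point. After a change of sign, $g\ge6\alpha>0$ near $x_0$. For small $r$, the function $h$ is then subharmonic in $B_r(x_0)$ and vanishes at $x_0$. It is not identically zero there, since $\R^3\setminus K$ is dense. So $h(x_1)>0$ for some $x_1\in B_r(x_0)$.

The function $h-\alpha|x-x_1|^2$ is subharmonic in $B_r(x_1)\setminus K$, positive at $x_1$, and non-positive on $K$. By the maximum principle, $h>\alpha r^2$ somewhere on $\partial B_r(x_1)$. As $r\to0$, this contradicts \eqref{flat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th2}]
Equation \eqref{NLS} is \eqref{SNLS} with $u=0$, $\gamma=1$, $\mu=0$ and $W_j=0$. By Lemma \ref{lem-asym}, it suffices to prove that every non-radiative solution $v$ is a standing wave with frequency $\omega\ge0$. Indeed, one then selects $Q(t)$ using $s=\frac12$, and interpolation gives the other values of $s$. If $a=0$, then $v=0$. So we assume that $K$ has positive measure.

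By Lemma \ref{lem-reg}, $v$, $\partial_tv$ and $\Delta v$ are bounded on $\R\times B_R$ for every $R$. Hence $v\in L^\infty(\R;W^{2,4}_{\rm loc})$. Put $G_k(v)=|v|^{2k}v$. We claim that
\begin{equation}\label{claim}
G_k(v(\cdot,x))\in\Hc_2\qquad\text{for all }x\in K,\ k\ge0.
\end{equation}
For $k=0$ this follows from Lemma \ref{lem-Rel} and continuity, because $\Omega(a)=\R^3\setminus K$ is dense.

Assume \eqref{claim} for some $k$. Fix $\theta\in\Tc_2\cup i\Tc_2$, and let $h_k(x)=\RE\int G_k(v(t,x))\theta(t)\,dt$. Then $h_k\in W^{2,4}_{\rm loc}$ and $h_k=0$ on $K$. The chain rule and \eqref{NLS} give
\[
\Delta h_k=g-(2k+1)\,a\,h_{k+1},
\]
where, with $G_k'$ and $G_k''$ the real differentials of $G_k$,
\[
g=\RE\int\Big(G_k'(v)[-i\partial_tv]+\sum_{l=1}^3G_k''(v)[\partial_lv,\partial_lv]\Big)\theta\,dt.
\]
The function $g$ is continuous. By Lemma \ref{lem-obst}, $a\,h_{k+1}=0$ almost everywhere. Since $h_{k+1}$ is continuous and $K$ is the essential support of $a$, we get $h_{k+1}=0$ on $K$. This proves \eqref{claim}.

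By Lemma \ref{lem-Hardy}, $|v|$ does not depend on $t$ on $K$. Thus $q=a|v|^2$ is a time-independent, bounded, compactly supported potential, and $v(t)=e^{it(\Delta+q)}v(0)$. Since $v(\cdot,x)\in\Hc_2$ for every $x$, the spectral measure of $v(0)$ with respect to $\Delta+q$ is carried by $[0,\infty)$. The spectrum of $\Delta+q$ in this half-line is a finite set. So either $v=0$ or
\[
v=\sum_{l=1}^me^{i\omega_lt}\phi_l,\qquad0\le\omega_1<\dots<\omega_m,
\]
with non-zero eigenfunctions $\phi_l$.

Suppose that $m\ge2$. The coefficient of $e^{i(\omega_m-\omega_1)t}$ in $|v|^2$ is $\phi_m\overline\phi_1$, and it must vanish on $K$. Then $\phi_1$ or $\phi_m$ vanishes on a set of positive measure. But an $H^1_{\rm loc}(\R^3)$ solution of $\Delta\phi=p\phi$, with $p$ real and bounded, which vanishes on a set of positive measure is identically zero (see \cite{dFG}). Hence $m=1$.
\end{proof}

\appendix
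\section{Proofs of Lemmas \ref{lem-comp}, \ref{lem-asym}, \ref{lem-reg}, and \ref{lem-uc}}\label{app}

For a solution bounded in $H^1$, $f$ is bounded in $L^1\cap L^2$ and $\partial_tU$ is bounded in $H^{-1}$. Consider a sequence of solutions that is uniformly bounded in $H^1$, on intervals exhausting $\R$, with uniformly convergent coefficients. By the theorems of Rellich and Arzel\`a--Ascoli, a subsequence converges in $\Yc$ to a solution. At each time the convergence is weak in $H^1$ and strong in $L^3_{\rm loc}$.

Let $\varphi$ be a Schwartz function. Duhamel's formula and the dispersive estimate give
\begin{equation}\label{weak}
\big|\langle U(t),S(t-\tau)\varphi\rangle-\langle U(s),S(s-\tau)\varphi\rangle\big|\lesssim|t-\tau|^{-1/2}\|\varphi\|_{L^1}
\end{equation}
whenever $t$ lies strictly between $\tau$ and $s$.

\begin{proof}[Proof of Lemma \ref{lem-comp}]
Take $\tau=0$ and $s\to\pm\infty$ in \eqref{weak}. This gives $|\langle U_k(t),S(t)\varphi\rangle|\lesssim|t|^{-1/2}\|\varphi\|_{L^1}$ uniformly in $k$. The bound passes to the limit, which is therefore non-radiative.
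\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-asym}]
The weak limit $U_+$ exists by \eqref{weak} with $\tau=0$. Pass to a subsequence with $U(t_k+\cdot)\to V$. Use \eqref{weak} with $\tau=t_k$ and $t=t_k+T$, taking $s\to\infty$ if $T>0$ and $s=0$ if $T<0$. Since $S(-t_k)\varphi\rightharpoonup0$, we obtain $|\langle V(T),S(T)\varphi\rangle|\lesssim|T|^{-1/2}\|\varphi\|_{L^1}$. Thus $V\in\Nc_n(a)$.

Put $R(t)=U(t)-S(t)U_+$, so that $R(t_k)\rightharpoonup V(0)$ in $H^1$. Let $J$ be convolution with a smooth compactly supported mollifier. If $a$ is Lipschitz, we also allow $J$ to be the identity. In either case $g=\Gamma^{-1}Jf[U]$ is bounded in $W^{1,6/5}$ and in $L^1(\langle x\rangle^2dx)$. For $s<s'$ set
\[
B_U(s,s')=-\langle\nabla S(s'-s)g(s),\nabla g(s')\rangle.
\]
We have $\|S(\sigma)\|_{L^{6/5}\to L^6}\lesssim\sigma^{-1}$, and the kernel of $\Delta S(\sigma)$ is $O(\sigma^{-5/2}+|x-y|^2\sigma^{-7/2})$. Hence
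\[
|B_U(s,s')|\lesssim\min\{(s'-s)^{-1},(s'-s)^{-5/2}\},
\]
which is integrable on the quadrant $s<t<s'$.

For $T_1<t<T_2$, Duhamel's formula gives
\begin{equation}\label{double}
\big\langle\nabla J\big(U(t)-S(t-T_1)U(T_1)\big),\nabla J\big(U(t)-S(t-T_2)U(T_2)\big)\big\rangle=\int_{T_1}^t\int_t^{T_2}B_U\,ds'ds.
\end{equation}
When $J$ is the identity, this follows from the mollified case by dominated convergence. Take $T_1=0$ and let $T_2\to\infty$. Since $S(-t)R(t)\rightharpoonup0$, we get
\[
\|\nabla JR(t_k)\|_{L^2}^2=\int_{-t_k}^0\int_0^\infty B_U(t_k+s,t_k+s')\,ds'ds+o(1).
\]
For each $s$, $f[U](t_k+s)\to f[V](s)$ in $L^1(\langle x\rangle^2dx)$. By the kernel bound, the integrand converges pointwise to $B_V(s,s')$. So the right-hand side tends to $\int_{-\infty}^0\int_0^\infty B_V$.

Now apply \eqref{double} to $V$ with $t=0$, and let $T_2\to\infty$ and then $T_1\to-\infty$. This shows that the last integral equals $\|\nabla JV(0)\|_{L^2}^2$. Together with weak convergence, we obtain $\nabla JR(t_k)\to\nabla JV(0)$ in $L^2$. This settles the case $s=1$. The case $0<s<1$ follows from the $H^1$ bound and interpolation, by letting $J$ tend to the identity.
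\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-reg}]
We prove by induction on $k$ that, for every $R$ as in the statement,
\[
\partial_t^lU\in L^\infty_tL^3(B_R)\quad(l\le k),\qquad\partial_t^lU\in L^\infty_tH^2(B_R)\quad(l\le k-1),
\]
with bounds of the required form. For $k=0$ this is the Sobolev inequality.

Assume it for $k$. Write $\delta_hg=g(\cdot+h)-g$ and $m(h)=\|\delta_h\partial_t^kU\|_{L^\infty_tL^3(B_R)}$. We claim that
\begin{equation}\label{df}
\|\delta_h\partial_t^kf\|_{L^\infty_tL^{3/2}_x}\le C_0\,m(h)+C_k|h|.
\end{equation}
For $k=0$ this follows from $U\in L^\infty_tL^6_x$. For $k\ge1$, $\partial_t^kf$ is the sum of $f'(U)\partial_t^kU$ and a polynomial, with bounded coefficients, in $U,\dots,\partial_t^{k-1}U$. These last functions are bounded on $\R\times B_R$ and Lipschitz in time with values in $L^3(B_R)$. So \eqref{df} follows from H\"older's inequality.

Formula \eqref{Duh} uses only the definition of a non-radiative solution. Split it with a smooth cutoff into the regions $\sigma\le2\delta$ and $\sigma\ge\delta$. In the second region, all $\sigma$-derivatives of the kernel of $S(\sigma)$ are $O_\delta(\sigma^{-3/2})$ on $B_R\times B_R$. So that part of $U$ has bounded time derivatives of all orders on $\R\times B_R$. In the first region we use $\|S(\sigma)\|_{L^{3/2}\to L^3}\lesssim\sigma^{-1/2}$ and \eqref{df}. This gives
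\[
m(h)\le CC_0\delta^{1/2}m(h)+C_{k,\delta}|h|.
\]
For small $\delta$ we obtain $m(h)\lesssim|h|$, that is, $\partial_t^{k+1}U\in L^\infty_tL^3(B_R)$.

Finally $\partial_t^kf\in L^\infty_tL^2_x$, so $\Delta\partial_t^kU=H\partial_t^kU-\partial_t^kf$ belongs to $L^\infty_tL^2(B_{2R})$. Interior elliptic regularity gives the $H^2$ bound and closes the induction. The H\"older bound follows from $H^2(B_R)\subset C^{0,1/2}(\overline B_R)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-uc}]
(i) We use Holmgren's theorem in the following form \cite[Theorem 8.6.8]{Hor}. Let $X_1\subset X_2$ be open and convex, and suppose that every characteristic hyperplane of a constant coefficient operator which meets $X_2$ also meets $X_1$. Then a solution in $X_2$ that vanishes in $X_1$ is zero. The characteristic hyperplanes of $H_j-\Delta$ are $\{t=\text{const}\}$. It remains to apply the theorem along a chain of balls in $\Omega$.

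(ii) Let $z$ be supported in $\R\times B_R$, with $z\in L^2_tH^2_x$ and $\partial_tz\in L^2_{t,x}$. Put $y=e^{\lambda|x|^2}z$ with $\lambda>0$. Then $e^{\lambda|x|^2}(\Delta-H_j)z=(L_s+L_a)y$, where
\[
L_s=\Delta-H_j+4\lambda^2|x|^2,\qquad L_a=-4\lambda\left(x\cdot\nabla+\tfrac32\right)
\]
are symmetric and antisymmetric, respectively. Their commutator is $8\lambda(-\Delta+4\lambda^2|x|^2)\ge48\lambda^2$. This gives the Carleman estimate
\[
48\lambda^2\|e^{\lambda|x|^2}z\|^2_{L^2_{t,x}}\le\|e^{\lambda|x|^2}(H_j-\Delta)z\|^2_{L^2_{t,x}}.
\]
The function $z=w/\cosh t$ satisfies $|(H-\Delta)z|\le C'|z|$. Applying the estimate to both components and taking $\lambda$ large gives $z=0$.
\end{proof}

\end{document}
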